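\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Bif}{\mathrm{Bif}}
\newcommand{\Rob}{\overline{\mathrm{int}\,\Bif}}
\newcommand{\eps}{\varepsilon}

\title{On robust bifurcations of endomorphisms of $\PP^k$ with a repeller of dimension larger than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the bifurcation locus in the space of holomorphic endomorphisms of $\PP^k$ of degree $d$, for $k,d\geq2$. We prove that a bifurcating map whose small Julia set contains a repeller of Hausdorff dimension larger than two is a limit of interior points of the bifurcation locus. This confirms an expectation of Dujardin. The same holds as soon as the smallest Lyapunov exponent of the equilibrium measure is less than $\frac k2\log d$.
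\end{abstract}

\setcounter{section}{-1}
\section{Notations}

\subsection{Endomorphisms and bifurcations}
We fix $k,d\geq 2$ and write $\HH$ for the space of holomorphic endomorphisms of $\PP^k=\PP^k(\C)$ of degree $d$. For $g\in\HH$, let $C(g)$ be the critical set, $\mu_g$ the equilibrium measure, and $J(g)$ its support. A point is \emph{postcritical} if it is a critical value of some iterate. A \emph{$J$-point} is a repelling periodic point in $J(g)$. For an ergodic measure $\nu$, we write $h(\nu)$ for its entropy and $\chi(\nu)$ for its smallest Lyapunov exponent. A \emph{repeller} is a compact, invariant, locally maximal and uniformly expanding set.

Let $L(g)$ be the sum of the $k$ Lyapunov exponents of $\mu_g$. This function is continuous and plurisubharmonic. The \emph{bifurcation locus} $\Bif$ is the support of $dd^cL$. We use the following facts; see \cite{DS} for the first two.

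\begin{itemize}
\item[(F1)] $J(g)$ is totally invariant and lower semicontinuous in $g$. The $J$-points are dense in it, and their continuations are $J$-points. The measure $\mu_g$ gives no mass to local analytic hypersurfaces.
\item[(F2)] The preimages of any point outside the exceptional set $E(g)$ equidistribute to $\mu_g$. The set $E(g)$ is algebraic, totally invariant, and contained in the critical set of some iterate. In particular it contains no $J$-point.
\item[(F3)] (\cite{BD2}) Given $\eps>0$, there is $l$ with the following property. Take a projective line which is not contained in the postcritical set, and a closed disc in it which avoids the critical values of $g^l$. For large $n$, at least $(1-\eps)d^{kn}$ inverse branches of $g^n$ are defined on the disc and have images of diameter $O(d^{-n/2})$.
\item[(F4)] (\cite{BBD}; see also \cite[Section 2]{Du}) Suppose that a $J$-point is a critical value of $g^N$, and that this fails for its continuation at maps arbitrarily close to $g$. Then $g\in\Bif$. Conversely, if a point moves holomorphically over a ball of $\HH$ and is never postcritical, then the ball is disjoint from $\Bif$.
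\end{itemize}

\subsection{Linearization and transitions}
Let $p$ be a $J$-point of period $\ell$ with multipliers $\lambda_1,\dots,\lambda_k$. We call $p$ \emph{simple} if the multipliers are distinct and non-resonant, and $|\lambda_1|<|\lambda_i|$ for $i\geq2$. This is an open condition. For such $p$, put $\Lambda=\mathrm{diag}(\lambda_1,\dots,\lambda_k)$. There is a Poincar\'e map $\Psi\colon\C^k\to\PP^k$, holomorphic in $g$, with
\[
\Psi(0)=p,\qquad g^\ell\circ\Psi=\Psi\circ\Lambda .
\]
It is injective on a small ball $U$ around $0$, and $\Psi(U)$ meets the cycle of $p$ only at $p$. We write $x=(x_1,x')\in\C\times\C^{k-1}$, $\pi(x)=x_1$, and $e_1,\dots,e_k$ for the standard basis. The level sets of $\pi$ are the strong unstable leaves of $p$.

A \emph{transition} at $x\in U$ is a germ of biholomorphism $\varphi$ at $x$ such that $g^N\circ\Psi\circ\varphi=\Psi$ for some $N\geq0$, called its \emph{length}. A \emph{loop} is a transition at $0$, and $\varphi(0)$ is its \emph{base point}. For instance, $\Lambda^{-1}$ is a loop. Transitions can be composed where this makes sense, and they have holomorphic continuations when $g$ varies. We often omit the sign $\circ$ and the dependence on $g$. We call a loop $\varphi$ \emph{twisting} if no coordinate of $\varphi(0)$ and no entry of $D\varphi(0)$ is zero.

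\subsection{Fold tangencies}\label{sfold}
A \emph{fold} is a germ which takes the form $(z,w)\mapsto(z^2,w)$ in suitable coordinates at the source and at the target. We say that a simple $J$-point $p$ has a \emph{fold tangency} if there are $Y\in U$ and $N\geq1$ such that the germ $G=\Psi^{-1}g^N\Psi$ is a fold at $Y$, $G(Y)=0$, and $e_1$ is not in the image of $DG(Y)$.

For all nearby maps, the critical values of $G$ form a graph $x_1=\gamma_g(x')$. Put $Z_g(x)=x_1-\gamma_g(x')$. Then
\[
z=\sqrt{Z_g\circ G},\qquad w=x'\circ G
\]
are coordinates near $Y$, holomorphic in $g$. Their origin is the continuation of $Y$, and $\partial_z$ spans the kernel of $DG(Y)$. The tangency persists exactly when $Z_g(0)=0$.

\section{Introduction}

In a holomorphic family of rational maps of $\PP^1$, the bifurcation locus is nowhere dense \cite{MSS,Ly}. Berteloot, Bianchi and Dupont \cite{BBD} extended the theory of stability to $\PP^k$ and asked whether the bifurcation locus can have interior points. Bianchi and Taflin \cite{BT} found a special family in which every parameter bifurcates, and Dujardin \cite{Du} proved that $\mathrm{int}\,\Bif\neq\emptyset$ for all $k,d\geq2$.

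This leads to a natural question: \emph{which bifurcations can be made robust by a small perturbation?} Several answers are known for particular maps. Taflin \cite{Ta} showed that bifurcating products of polynomials in $\PP^2$ belong to $\Rob$. Biebler \cite{Bi} showed the same for the Latt\`es maps of $\PP^2$ whose degree is large in terms of the underlying torus. Further open sets of bifurcations were found for skew products \cite{AB} and near them \cite{GTV}. All these constructions perturb a map with a special algebraic form. For general maps, Berteloot and Bianchi \cite{BB} estimated the Hausdorff dimension of $\Bif$ by means of Lyapunov exponents.

Among the open problems of \cite[Section 5]{Du}, Dujardin proposed a general mechanism. He expected that, generically, a collision of the postcritical set with a repeller of dimension larger than two produces a massive set of bifurcations. The model is the theorem of Moreira and Yoccoz \cite{MY} on stable intersections of Cantor sets. The difficulty here is that repellers are not conformal and that only finitely many parameters are available.

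We prove that such a collision is always accumulated by open sets of bifurcations. Our main result is stated in terms of measures.

\begin{theorem}\label{main}
Let $f\in\HH$. Suppose that $J(f)$ carries an ergodic measure $\nu$ with
\[
0<2\chi(\nu)<h(\nu).
\]
Then $f$ has a neighborhood $\mathcal U$ such that $\Bif\cap\mathcal U\subset\Rob$.
\end{theorem}

\begin{corollary}\label{cdim}
If $f\in\Bif$ and $J(f)$ contains a repeller of Hausdorff dimension larger than two, then $f\in\Rob$.
\end{corollary}

A proper intersection of the postcritical set with a transitive repeller in $J(f)$ implies $f\in\Bif$ \cite[Section 2]{Du}. So Corollary \ref{cdim} confirms Dujardin's expectation. No genericity assumption is needed, and the bifurcation need not involve the large repeller.

\begin{corollary}\label{cmu}
If $f\in\Bif$ and $\chi(\mu_f)<\frac k2\log d$, then $f\in\Rob$. In particular, inside the open set $\{L<\frac{k^2}2\log d\}$, the bifurcation locus is the closure of its interior.
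\end{corollary}

For comparison, the minimum of $L$ on $\HH$ is at least $\frac k2\log d$ \cite{BD1}.

Theorem \ref{main} can also be read as a dichotomy. For a rational map of $\PP^1$, Ruelle's inequality gives $h(\nu)\leq2\chi(\nu)$ whenever $\chi(\nu)>0$. Thus a bifurcating endomorphism of $\PP^k$ either is a limit of robust bifurcations, or satisfies this one-dimensional inequality on its small Julia set.

Our proof follows the scheme that Shinohara \cite{Sh} introduced for wild homoclinic classes of $C^1$-diffeomorphisms. He first uses the transitions of \cite{BDP} to make a tangency more degenerate, and places it on a strong invariant manifold. He then unfolds it in an explicit model, and finds a cycle of different index which stays connected to the original class. We also create a tangency with an extra coincidence along a strong manifold. Its unfolding gives an almost neutral cycle which stays connected to $J$, and then a blender. The local perturbations of \cite{Sh} do not exist in $\HH$. We replace them by a rigidity argument, which forces the coincidence to occur on a given hypersurface of parameters.

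Other ideas are borrowed as follows. Blenders near neutral cycles come from \cite{BoD} and, in the complex setting, from \cite{Du,Ta}. The rescaling is modeled on \cite{Mc}; two-parameter unfoldings of real tangencies are studied in \cite{LLST}. The rigidity argument combines the $\lambda$-lemma \cite{MSS} with the magnification of near overlaps, as in \cite{Na,FHOR}. The extraction of a dominated system is in the spirit of \cite{Ka,AMS}.

We do not claim that $f$ itself is an interior point of $\Bif$, and we do not treat subfamilies of $\HH$. We also leave the converse open.

\begin{problem}
Are the maps which satisfy the hypothesis of Theorem \ref{main} dense in $\mathrm{int}\,\Bif$?
\end{problem}

In Section \ref{outline} we reduce the theorem to two propositions and collect some generic properties. The propositions are proved in Sections \ref{create} and \ref{unfold}.

\section{Outline of the proof}\label{outline}

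\begin{definition}
A fold tangency of $g_0$ is \emph{degenerate} if there are transitions $\psi_0,\psi_1$ at $Y$ such that:
\begin{itemize}
\item[(DT1)] $\partial_z(\pi\psi_i)(Y)\neq0$ for $i=0,1$;
\item[(DT2)] on some complex surface through $g_0$, the map $g_0$ is an isolated common zero of the functions $Z_g(0)$ and $\pi\psi_0(Y)-\pi\psi_1(Y)$.
\end{itemize}
\end{definition}

In other words, two preimages of the point of tangency lie on one strong unstable leaf, and this coincidence can be broken while the tangency is kept.

\begin{proposition}\label{pcreate}
Under the hypothesis of Theorem \ref{main}, $f$ has a neighborhood $\mathcal U$ such that every map in $\Bif\cap\mathcal U$ is a limit of maps with a degenerate tangency.
\end{proposition}

\begin{proposition}\label{punfold}
Every map with a degenerate tangency belongs to $\Rob$.
\end{proposition}

Theorem \ref{main} follows at once from these two propositions.

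\begin{proof}[Proof of the corollaries]
The Hausdorff dimension of a repeller is at most the zero of the decreasing function $s\mapsto P(s)$, where $P(s)$ is the subadditive pressure formed with the $s$ smallest real singular values \cite{BCH}. If the dimension exceeds two, then $P(2)>0$. The two smallest real singular values of a complex matrix are equal. Hence the variational principle \cite{CFH} gives an ergodic measure on the repeller with $h(\nu)-2\chi(\nu)>0$. This proves Corollary \ref{cdim}. For Corollary \ref{cmu}, recall that $h(\mu_f)=k\log d$, that $\chi(\mu_f)>0$ \cite{BD1}, and that $\chi(\mu_f)\leq L(f)/k$.
\end{proof}

We need some generic properties. They rest on the following results of Gorbovickis and Taflin. For one marked point, the first item is due to Fakhruddin \cite{Fa}.

\begin{lemma}[\cite{GT}]\label{lgt}
\begin{enumerate}
\item Fix finitely many periods. Consider the maps in $\HH$ with marked periodic points of these exact periods, on distinct cycles, and with no multiplier equal to $1$. They form an irreducible variety.
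\item There is $\ell_0$ with the following property. Take three distinct cycles of period at least $\ell_0$ and one multiplier of each. These multipliers are algebraically independent functions of the map.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lgen}
There is a set $\GG\subset\HH$, the complement of countably many proper algebraic subsets, such that each $g\in\GG$ has the following properties.
\begin{itemize}
\item[(G1)] No $J$-point is postcritical. The multipliers of each $J$-point are multiplicatively independent.
\item[(G2)] Three multipliers of $J$-points as in Lemma \ref{lgt}(2) have independent differentials at $g$. So do a ratio of two multipliers of a $J$-point and a ratio of two multipliers of another $J$-point, if the periods are distinct and at least $\ell_0$.
\item[(G3)] $C(g)$ is irreducible and $E(g)$ has codimension at least two. For each $N$, the map $g^N$ is a fold at the general point of each component of its critical set.
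\item[(G4)] If $1\leq q<k$ and $ks\neq mq$, there is no non-zero section $\omega$ of $\mathrm{Sym}^m\Omega^q_{\PP^k}\otimes K_{\PP^k}^{-s}$ such that $g^*\omega$ is a constant multiple of $\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Each property fails on a countable union of algebraic sets, and we must show that these sets are proper. We test them on the products $(z_i^d+c_i)_{i=1}^k$, using Lemma \ref{lgt}(1) when periodic points are marked.

For (G1), take the $c_i$ large and general. The first part of (G2) is Lemma \ref{lgt}(2). For the second part, let $m(c)$ and $\tilde m(c)$ be the multipliers of two cycles of $z^d+c$ with the given periods. They are non-constant algebraic functions. Whichever ratios we choose, they become $m(c_i)/m(c_j)$ and $\tilde m(c_{i'})/\tilde m(c_{j'})$ on the products. If these are dependent, then $\{i,j\}=\{i',j'\}$, and $d\log m$ is a constant multiple of $d\log\tilde m$. Continue this identity to a zero of $m$. There the second cycle is repelling, so only the first form has a pole. This is a contradiction.

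For (G3), the evaluation of $1$-jets is a submersion. So for general $g$ the Jacobian divisor is smooth outside the locus of corank at least two, which has codimension four. It is therefore reduced and irreducible. It is not periodic, as one sees on products with large $c_i$. By (F2), $E(g)$ then contains no hypersurface. Also, no hypersurface lies in two of the sets $g^{-i}(C(g))$, so the Jacobian divisor of $g^N$ is reduced. At a general ramification point a finite map has the form $(z^e,w)$, and here $e=2$.

For (G4), note that the pullback on $K^{-s}$ is meromorphic. After clearing denominators, $c_1g^*\omega=c_2\omega$ is a closed condition on $(g,[\omega],[c_1:c_2])$. So it suffices to find one map with no solution. Take the product of $k$ copies of a hyperbolic polynomial with two repelling fixed points of different exponents $\chi_1,\chi_2$. For each $j$ and each $\eps>0$, the repelling periodic points with all exponents $\eps$-close to $\chi_j$ are Zariski dense. Suppose $g^*\omega=c\,\omega$. At such a point of period $n$ where $\omega\neq0$, the number $c^n$ is an eigenvalue of the action of $Dg^n$ on the fibre. Letting $\eps\to0$ gives $\log|c|=(mq-ks)\chi_j$ for $j=1,2$, which is impossible.
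\end{proof}

Since $L$ is continuous, $dd^cL$ gives no mass to proper algebraic sets. Hence
\begin{equation}\label{edense}
\Bif\cap\GG\text{ is dense in }\Bif.
\end{equation}
Moreover, by (F4) and (G1),
\begin{equation}\label{emis}
\text{every map with a postcritical $J$-point belongs to }\Bif.
\end{equation}

\section{Creation of a degenerate tangency}\label{create}

\subsection{Strategy for the proof of Proposition \ref{pcreate}}
We state five lemmas and deduce the proposition from them. The first lemma turns the hypothesis on $\nu$ into an open condition.

\begin{lemma}\label{lkatok}
Under the hypothesis of Theorem \ref{main}, there are a neighborhood $\mathcal U$ of $f$, concentric balls $B'\Subset B$ in a chart, integers $N,r$, and $\theta>0$ with $r\theta^2>1$, such that the following holds for $g\in\mathcal U$. The ball $B'$ meets $J(g)$. There are $r$ distinct contracting inverse branches of $g^N$, defined near $\overline B$ and with values in $B'$. Every composition $\phi$ of $n$ of them satisfies $\|D\phi\|\geq\theta^n$ on $B$.
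\end{lemma}

The next two lemmas provide transitions and a tangency in general position.

\begin{lemma}\label{ltwist}
If $g\in\GG$, every simple $J$-point of $g$ has a twisting loop.
\end{lemma}

\begin{lemma}\label{lfold}
Let $p$ be a simple $J$-point of $g_0\in\Bif\cap\GG$. Arbitrarily close to $g_0$ there is a map for which $p$ has a fold tangency, together with a transition $\psi$ at $Y$ such that $\partial_z(\pi\psi)(Y)\neq0$.
\end{lemma}

For a loop $u$, put
\[
b_u=\pi u(0),\qquad a_u=\partial_1(\pi u)(0).
\]
These are holomorphic functions of $g$. Let $E_{11}$ be the matrix of $x\mapsto x_1e_1$. In the next lemma we use the maximum norm on $\C^k$.

\begin{lemma}\label{lsystem}
Let $p$ be a simple $J$-point of $g_0\in\mathcal U\cap\GG$. There are a neighborhood $\mathcal N$ of $g_0$, a polydisc $B_0\subset U$ centred at $0$, and loops $\sigma,\tau,F_1,\dots,F_R$, called \emph{letters}, such that the following holds on $\mathcal N$.
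\begin{enumerate}
\item Each letter $F$ maps $\overline{B_0}$ into $\frac12B_0$, and $\|DF-a_FE_{11}\|<|a_F|/10$ on $\overline{B_0}$.
\item $\sigma=\Lambda^{-j}$ for some $j$, the eigenvalues of $\Lambda^j$ are distinct and non-resonant, and $\tau$ is twisting.
\item $F_1,\dots,F_R$ are distinct, have the same length, and $\sum_i|a_{F_i}|^2>4$.
\end{enumerate}
\end{lemma}

A \emph{word} is a composition of letters. A non-empty word $u$ has a fixed point in $B_0$. It is a limit of preimages of $p$, so it is a $J$-point. Let $\lambda_u^{-1}$ be the eigenvalue of largest modulus of $Du$ at this point, and put $\lambda=\lambda_\sigma=\lambda_1^j$. The last lemma is the main step.

\begin{lemma}\label{lcross}
Let $\Delta\Subset\mathcal N$ be a holomorphic disc. Suppose that $\log|\lambda_u|/\log|\lambda|$ is not constant on $\Delta$ for some word $u$. Then there are words $u_0,u_1$ such that $b_{u_0}-b_{u_1}$ has an isolated zero in $\Delta$.
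\end{lemma}

\begin{proof}[Proof of Proposition \ref{pcreate}]
Take $\mathcal U$ from Lemma \ref{lkatok}, and a map in $\Bif\cap\mathcal U$. By (\ref{edense}) we may assume that it lies in $\GG$.

We first find a simple $J$-point. Fix two $J$-points with distinct periods at least $\ell_0$. By (F4) and (\ref{emis}), arbitrarily close to our map there is a connected smooth piece of hypersurface contained in $\Bif$. By (G2), if some ratio of multipliers of the first point is constant on this piece, then no ratio of multipliers of the second is. So for one of the two points, say $p$, the multipliers have distinct moduli somewhere on the piece. By (\ref{edense}) and (G1), there is $g_0\in\Bif\cap\GG\cap\mathcal U$ nearby for which $p$ is simple.

Apply Lemma \ref{lsystem}. The fixed points of the words $\sigma^n\tau$ tend to $0$ and differ from $0$, so their periods tend to infinity. Choose three such words $v_1,v_2,v_3$ whose fixed points have distinct periods at least $\ell_0$. By (G2) we can shrink $\mathcal N$ so that the forms $d\log\lambda_{v_i}$ are independent at each point.

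Lemma \ref{lfold} gives a fold tangency and a transition $\psi$ for some map in $\mathcal N$. By (G1), the set $\{Z_g(0)=0\}$ is a hypersurface. Let $M$ be a small connected open subset of its regular part on which $\partial_z(\pi\psi)(Y)\neq0$. The three forms $d\log\lambda_{v_i}$ span a space of dimension at least two on $TM$. Hence they are not all multiples of $d\log\lambda$ there, and some ratio $\log|\lambda_{v_i}|/\log|\lambda|$ is non-constant on a small embedded disc $\Delta\subset M$. Lemma \ref{lcross} gives words $u_0,u_1$ for this disc.

Put $\psi_i=u_i\sigma^m\psi$. As $m\to\infty$ we have, uniformly on $\Delta$,
\[
\pi\psi_i(Y)\to b_{u_i},\qquad \lambda^m\partial_z(\pi\psi_i)(Y)\to a_{u_i}\,\partial_z(\pi\psi)(Y).
\]
The second limit does not vanish, since $a_u\neq0$ for every word by Lemma \ref{lsystem}(1). So (DT1) holds for large $m$. By Hurwitz's theorem, $\pi\psi_0(Y)-\pi\psi_1(Y)$ has an isolated zero in $\Delta$. A surface through this zero which contains $\Delta$ and is transverse to $M$ gives (DT2).
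\end{proof}

\subsection{Proof of Lemma \ref{lkatok}}
This is Katok's construction \cite{Ka}, carried out for inverse branches as in \cite{BD1}.

\begin{proof}
Write $\chi=\chi(\nu)$ and $h=h(\nu)$, and fix a small $\eps>0$. Since $\chi>0$, the logarithm of the Jacobian is integrable. In the natural extension, the Oseledets--Pesin reduction gives almost every orbit a chart, which does not expand distances, and a radius, which changes by a factor at most $e^\eps$ at each step. The inverse branch of $f$ along the orbit is defined on the ball of that radius. In the charts its derivative is $\eps$-close, on the whole ball, to a block diagonal matrix $\mathrm{diag}(A,A')$. The singular values of $A$ lie in $[e^{-\chi-\eps},e^{-\chi+\eps}]$. We have $\|A'\|\leq e^{-\chi'+\eps}$, where $\chi'>\chi$ is the next exponent. The block $A'$ is absent if all exponents are equal.

So these branches contract and can be composed indefinitely. They send the cone $\{(\xi,\xi'):|\xi'|\leq|\xi|\}$ into a fixed thinner cone. They multiply $|\xi|$, for vectors in the cone, by at least $e^{-\chi-O(\eps)}$.

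By the Brin--Katok formula, there are $\delta>0$ and a set $X$ of positive measure on which the $(N,\delta)$-Bowen balls have measure at most $e^{-N(h-\eps)}$ for all large $N$. Shrink $X$ so that the radii are bounded below and the charts are almost identical on $X$. Take $B'\Subset B$ around its points, with diameter much smaller than $\delta$. For infinitely many $N$, the points of $X$ which return to $X$ at time $N$ have measure bounded below. Hence they include at least $e^{N(h-2\eps)}$ orbits which are $(N,\delta)$-separated.

Each of these orbits gives an inverse branch of $f^N$ from $B$ into $B'$. The branches are distinct, since all their intermediate images have diameter less than $\delta$. They send the cone strictly into itself, and multiply $|\xi|$ by more than $\theta=e^{-N(\chi+O(\eps))}$. As $h>2\chi$, we have $r\theta^2>1$ for small $\eps$. These conditions are open in $\HH$, and $B'$ meets $J(g)$ by (F1).
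\end{proof}

\subsection{Proof of Lemma \ref{ltwist}}
We begin with an elementary fact. Let $D$ be an invertible diagonal contraction, and let $H$ be a holomorphic germ at $0$. For $\rho\in\C$, let $H_\rho$ be the sum of the monomials of $H$ which are multiplied by $\rho$ under $D$. This is a polynomial, and $H(D^nx)=\sum_\rho\rho^nH_\rho(x)$ for large $n$.

\begin{lemma}\label{lexp}
\begin{enumerate}
\item If $H(D^nx)=0$ for all large $n$, then $H_\rho(x)=0$ for all $\rho$.
\item If the multipliers of $p$ are multiplicatively independent, a non-zero germ at $0$ in a diagonal matrix $T$ is non-zero at $T=\Lambda^{-n}$ for infinitely many $n$.
\item Let $\varphi$ be a twisting loop of a simple $J$-point. If $x\neq\tilde x$, then $\pi\varphi\Lambda^{-n}$ separates $x$ and $\tilde x$ for infinitely many $n$. If $\xi\neq0$, then $d(\pi\varphi\Lambda^{-n})_x\xi\neq0$ for infinitely many $n$. The same holds for a power of $\Lambda$ whose eigenvalues are distinct and non-resonant.
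\end{enumerate}
\end{lemma}

\begin{proof}
For (1), keep the non-zero terms with $|\rho|$ maximal. After division by $|\rho|^n$ they form a non-trivial finite trigonometric sum, which cannot tend to zero. Item (2) is the case $x=(1,\dots,1)$. For (3), apply (1) to $\pi\varphi(x)-\pi\varphi(\tilde x)$ and to $d(\pi\varphi)_x\xi$. Their components for $\rho=\lambda_i^{-1}$ are $D\varphi(0)_{1i}(x_i-\tilde x_i)$ and $D\varphi(0)_{1i}\xi_i$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ltwist}]
By (G1), every preimage of $p$ in $\Psi(U)$ gives the base point of a loop. By (F1) and (F2), no non-zero germ at $0$ vanishes at all base points near $0$. In particular there is a loop $\varphi_1$ whose base point has no zero coordinate.

For loops $\varphi,\tilde\varphi$ and a small diagonal matrix $T$, the derivative of $\varphi T\tilde\varphi$ at $0$ is
\begin{equation}\label{eprod}
D\varphi(0)\,T\,D\tilde\varphi(0)+O(|T|^2).
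\end{equation}
It suffices to find a loop $\tilde\varphi$ such that $D\tilde\varphi(0)$ has no zero entry. Indeed, by (\ref{eprod}) and Lemma \ref{lexp}(2), $\varphi_1\Lambda^{-n}\tilde\varphi$ is then twisting for a suitable $n$. Assume that there is no such loop. We construct a tensor which contradicts (G4).

\emph{Step 1: a tensor preserved by the loops.} Let $\mathbb G$ be the set of invertible matrices $X$ for which some loop $\varphi$ has $D\varphi(0)_{ij}\neq0$ whenever $X_{ij}\neq0$. It is the intersection of $\mathrm{GL}_k$ with finitely many coordinate subspaces, and it contains the diagonal matrices. By (\ref{eprod}) and Lemma \ref{lexp}(2), it is stable under products. So it is an algebraic group.

Its identity component spans a proper coordinate subalgebra $\mathfrak a$ which contains the diagonal. One of the spaces $\mathfrak ae_j$ is a proper $\mathfrak a$-invariant subspace, of codimension $q$ say, with $1\leq q<k$. All $\mathfrak a$-invariant subspaces are coordinate subspaces, and $\mathbb G$ permutes those of codimension $q$. Let $\omega_0\in\mathrm{Sym}^m\bigwedge^q(\C^k)^*$ be the product of the coordinate $q$-forms which define them. Then $\mathbb G$ preserves the line $\C\omega_0$.

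If $x=\tilde\varphi(0)$ is a base point near $0$, then $D\varphi(x)=D(\varphi\tilde\varphi)(0)D\tilde\varphi(0)^{-1}\in\mathbb G$. Hence $D\varphi(x)\in\mathbb G$ for all $x$ near $0$. So every loop preserves the constant line field $\C\omega_0$.

\emph{Step 2: descent to $\PP^k$.} Let $x,\tilde x$ be regular points of $\Psi$ with the same image. We claim that $\Psi$ pushes $\C\omega_0$ at $x$ and at $\tilde x$ to the same germ of line field. Join $0$ to $x$ and to $\tilde x$ through regular points. The images of the two paths form a closed path based at $p$. Perturb it, keeping $p$, to a path $\gamma$ which avoids the postcritical set and consists of finitely many simple arcs in projective lines.

By (F3), the proportion of the $d^{kn}$ lifts of $\gamma$ under $g^n$ which have small diameter tends to one. By (F2), a definite proportion of the lifts start near $p$. So some lift lies in $\Psi(U)$. Pushing $\C\omega_0$ forward along this lift gives an analytic continuation along $\gamma$. Both ends of the lift are base points of loops. By Step 1, the initial and the final germ are both the germ of $\Psi_*\C\omega_0$ at $p$. Uniqueness of analytic continuation along the two halves of $\gamma$ proves the claim.

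The map $\Psi$ is locally finite, and its image contains $\PP^k\setminus E(g)$. So $\Psi_*\C\omega_0$ is a meromorphic line field there. By (G3) it extends to $\PP^k$. There are loops of every large length, so this field is invariant under all large iterates of $g$, and hence under $g$.

\emph{Step 3: the contradiction.} Represent the field by a section $\omega$ of $\mathrm{Sym}^m\Omega^q\otimes\mathcal O(e)$ which vanishes on no hypersurface. After replacing $\omega$ by a power, we have $e=(k+1)s$, that is, $\mathcal O(e)=K^{-s}$. The rational function $g^*\omega/\omega$ has its divisor on the irreducible hypersurface $C(g)$, so it is constant.

At a general point, $\omega$ is a product of $m$ non-zero $q$-forms. So it restricts to a non-zero section of $K^m_{\PP^q}\otimes\mathcal O(e)$ on a general $q$-plane. Thus $(k+1)s\geq m(q+1)$. Since $q<k$, this gives $ks>mq$, contrary to (G4).
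\end{proof}

\subsection{Proof of Lemma \ref{lfold}}
Let $p$ be simple. To a loop $\varphi$ with $a_\varphi\neq0$ we attach its \emph{jet}
\[
j(\varphi)=\bigl(\varphi(0),[D\varphi(0)e_1]\bigr)\in\C^k\times\C^{k-1},
\]
where we use the affine chart $\xi_1=1$ of $\PP^{k-1}$. Let $S_g$ be the set of jets. The loop $\Lambda^{-1}$ acts on $\C^{2k-1}$ as the diagonal contraction $D$ with entries $\lambda_i^{-1}$ $(i\geq1)$ and $\lambda_1/\lambda_i$ $(i\geq2)$. We have $DS_g\subset S_g$.

\begin{lemma}\label{ljets}
Let $p$ be a simple $J$-point of $g_0\in\GG$. For all $g$ near $g_0$, no non-zero germ at $0\in\C^{2k-1}$ vanishes on $S_g$ near $0$.
\end{lemma}

\begin{proof}
We first show that $S_{g_0}$ lies in no algebraic hypersurface. Let $P(x,\xi)$ be a non-zero polynomial, homogeneous in $\xi$ and divisible by $\xi_1$. Let $\varphi$ be a twisting loop, and put $y=\varphi(0)$ and $X=D\varphi(0)$. Evaluate $P$ on the image of $(0,e_1)$ under $T_2\varphi T_1\varphi$, where $T_1,T_2$ are diagonal. The part of lowest degree in $T_1$ is $P(T_2y,T_2XT_1Xe_1)$. This is not identically zero, because $\varphi$ is twisting. By Lemma \ref{lexp}(2), applied twice, we can take powers of $\Lambda^{-1}$ for $T_1$ and $T_2$ and obtain a non-zero value.

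Consequently, for each $n_0$, there are finitely many loops whose jets lie on no hypersurface of degree at most $n_0$. This remains true for $g$ near $g_0$.

Now suppose that a non-zero germ vanishes on $S_g$ near $0$. Choose such a germ $H$ with minimal order at $0$. If the order is at least two, some partial derivative of $H$ has smaller order. So this derivative is non-zero at a jet $j(\varphi)$ close to $0$. The loop $\varphi$ induces a local biholomorphism $\hat\varphi$ from $0$ to $j(\varphi)$, which sends jets near $0$ to jets. Then $H\circ\hat\varphi$ vanishes on $S_g$ near $0$ and has order one, a contradiction. Hence $dH(0)\neq0$.

So $H_\rho\neq0$ for some entry $\rho$ of $D$. The degree of $H_\rho$ is at most a constant $n_0$, independent of $g$ near $g_0$. By Lemma \ref{lexp}(1), $H_\rho$ vanishes on $S_g$. This contradicts the previous paragraph.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lfold}]
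By (F4), $p$ is postcritical for some $g_1$ arbitrarily close to $g_0$. Take a disc $(g_{[t]})$ with $g_{[0]}=g_1$, in a line which meets $\GG$. All but countably many of its points belong to $\GG$.

A critical point which lands on $p$ is not in $E(g_1)$, so it has a preimage in $\Psi(U)$. Hence there are $N$ and a critical point $Y_0\in U$ of $G_t=\Psi^{-1}g_{[t]}^N\Psi$ at $t=0$ with $G_0(Y_0)=0$. The germ $(t,x)\mapsto(t,G_t(x))$ at $(0,Y_0)$ is finite. Its critical values form a hypersurface $V$. By (G1), $V$ does not contain the $t$-axis. So $V$ has a reduced equation $P(t,x)=0$, where $P$ is a Weierstrass polynomial in $t$.

Let $V'\subset V$ be the union of the singular locus and the images of the critical points at which $G_t$ is not a fold. No component of the critical set lies in a slice $t=\mathrm{const}$. So by (G3), $V'$ is a nowhere dense analytic subset of $V$. Its projection to the $x$-space lies in $\{r(x)=0\}$ for some non-zero germ $r$. At a point of $V\setminus V'$, the form $d_xP$ is non-zero, and its kernel is the image of the derivative of a fold. Therefore
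\[
H(x,\xi')=r(x)\prod_{t:\,P(t,x)=0}d_xP(t,x)(1,\xi')
\]
is a non-zero holomorphic germ at $0\in\C^{2k-1}$.

Decompose $H$ with respect to the matrix $D$ of $g_1$. Let $\rho_0$ be the largest $|\rho|$ with $H_\rho\neq0$, and put $H_*=\sum_{|\rho|=\rho_0}H_\rho$. Let $n\to\infty$ along a sequence for which the arguments of all entries of $D^n$ tend to zero. Then $\rho_0^{-n}H\circ D^n\to H_*$ locally uniformly. By Lemma \ref{ljets}, there is a loop $\varphi$ with $H_*(j(\varphi))\neq0$.

Since $P(t,0)$ is a power of $t$, the equation $P(t,\Lambda_t^{-n}\varphi_t(0))=0$ has an exponentially small root $t_n$. Hence
\[
D_{t_n}^nj(\varphi_{t_n})=D^n\bigl(j(\varphi)+o(1)\bigr),
\]
and $H$ does not vanish at this point for large $n$. So, at $t=t_n$, the point $\Lambda^{-n}\varphi(0)$ is the value of $G_t$ at a fold point $Y$. Moreover, $\Lambda^{-n}D\varphi(0)e_1$ is not in the image of $DG_t(Y)$. Thus $\varphi^{-1}\Lambda^nG_t$ defines a fold tangency.

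Finally, the twisting loop $\varphi_*$ of $g_0$ persists. By Lemma \ref{lexp}(3), $\psi=\varphi_*\Lambda^{-m}$ has the required property for a suitable $m$.
\end{proof}

\subsection{Proof of Lemma \ref{lsystem}}
\begin{proof}
We work at $g_0$, since the conclusions are open conditions. For a composition $\phi$ of the branches of Lemma \ref{lkatok}, put $R(\phi)=\sup_B\|D\phi\|$ and $R'(\phi)=\sup_{B'}\|D\phi\|$. Let $\Sigma_n$ and $\Sigma_n'$ be the sums of $R(\phi)^2$ and of $R'(\phi)^2$ over the compositions of $n$ branches. Then $\Sigma_n\geq(r\theta^2)^n\to\infty$, and $\Sigma_{n+1}\leq C\Sigma_n'$ for a constant $C$.

For infinitely many $n$ we have $\Sigma_{n+1}\geq\Sigma_n$, and so $\Sigma'_n\geq\Sigma_n/C$. Call $\phi$ \emph{good} if $R'(\phi)^2\geq R(\phi)^2/(2C)$. For these $n$, the sum of $R(\phi)^2$ over the good $\phi$ is at least $\Sigma_n/(2C)$. By Montel's theorem, the maps $D\phi/R(\phi)$ with $\phi$ good form a normal family on $B$, and none of its limits is identically zero.

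We now connect $B$ to $p$. By (G1) and (F2), there is an inverse branch $\eta_0$ of an iterate from a neighborhood of $p$ into $B$. The fixed point of one of the given branches is a $J$-point, so it also has a regular preimage in $\Psi(U)$. Composing with a power of that branch, we get an inverse branch $\eta_1$ from a neighborhood of $\overline B$ into $\Psi(U)$. The maps
\[
\tilde\phi=\Psi^{-1}\eta_1\phi\,\eta_0\Psi
\]
are loops defined on a fixed ball. For fixed $n$ they are distinct and have the same length. By compactness, there are a point $x_*$ and a matrix-valued function $\Theta\not\equiv0$ with the following property. Every neighborhood of $(x_*,\Theta)$ contains the pairs $(\tilde\phi(0),D\tilde\phi/R(\phi))$ for a set of $\phi$ with a common $n$ and with $\sum R(\phi)^2$ arbitrarily large.

By Lemma \ref{ljets}, there is a loop $\varphi_1$ with base point close to $0$ such that $\xi=\Theta(\varphi_1(0))D\varphi_1(0)e_1\neq0$. Let $\varphi_*$ be a twisting loop. By Lemma \ref{lexp}(3), there is a large $m$ with $d(\pi\varphi_*\Lambda^{-m})_{x_*}\xi\neq0$. Put $\hat\phi=\varphi_*\Lambda^{-m}\tilde\phi\varphi_1$. Fix a small neighborhood of $(x_*,\Theta)$, and consider the corresponding $\phi$ with $n$ large. The loops $\hat\phi$ are defined and uniformly bounded near a fixed polydisc $\overline{B_0}$, and
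\[
\|D\hat\phi\|\leq C'R(\phi)\ \text{ on }B_0,\qquad|a_{\hat\phi}|\geq R(\phi)/C'.
\]

We have $\lambda_1^j\Lambda^{-j}\to E_{11}$. By the Cauchy estimates, if $j$ is large, then $\sigma=\Lambda^{-j}$, $\tau=\sigma\varphi_*\sigma$ and all the loops $\sigma\hat\phi\sigma$ satisfy (1). The choice of $j$ does not depend on $\phi$. Item (2) follows from (G1). Since $|a_{\sigma\hat\phi\sigma}|\geq|\lambda_1|^{-2j}R(\phi)/C'$, we obtain (3) by choosing a set of $\phi$ with $\sum R(\phi)^2$ large enough.
\end{proof}

\subsection{Proof of Lemma \ref{lcross}}
We first record some estimates. They are uniform on $\Delta$ and over all words $u$.

By Lemma \ref{lsystem}(1), each letter $F$ sends the cone $\{|\xi'|\leq|\xi_1|\}$ into $\{|\xi'|\leq|\xi_1|/9\}$. It multiplies $\xi_1$ by a factor which differs from $a_F$ by less than $|a_F|/10$. In particular,
\begin{equation}\label{elower}
|a_u|\geq\prod\bigl(|a_F|/2\bigr),
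\end{equation}
where the product is over the letters of $u$. The letters map $B_0\times\{|\xi'|<1\}$ into a fixed compact subset, so they contract its Kobayashi metric uniformly. The logarithm of the above factor, divided by $a_F$, is a bounded holomorphic function on this domain. The usual distortion argument then gives $\|Du\|\leq C|a_u|$ on $B_0$. This has two consequences. First,
\begin{equation}\label{erate}
|a_{u^n}|^{1/n}\to|\lambda_u|^{-1}.
\end{equation}
Second, by the Cauchy estimates, for all words $u$ and $v$,
\begin{equation}\label{ezoom}
b_{u\sigma^mv}=b_u+a_u\lambda^{-m}\bigl(b_v+o(1)\bigr)\qquad(m\to\infty).
\end{equation}

Call a family of holomorphic functions on $\Delta$ \emph{non-crossing} if any two of them are either identical or nowhere equal. This property is preserved by the operations $\kappa\mapsto\alpha\kappa+\beta$, where $\alpha,\beta$ are holomorphic and $\alpha$ has no zero. By Hurwitz's theorem it passes to limits. If $\kappa_0,\kappa_1,\kappa_2$ are non-crossing and $\kappa_1\neq\kappa_0$, then the ratio
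\begin{equation}\label{eratio}
(\kappa_2-\kappa_0)/(\kappa_1-\kappa_0)
\end{equation}
is constant or omits $0$ and $1$. By Montel's theorem, a sequence of such ratios which is bounded at one point is locally bounded. The same is true for their inverses.

\begin{proof}[Proof of Lemma \ref{lcross}]
Suppose that the conclusion fails. Then $K=\{b_u\}$ is non-crossing, where we include the empty word. Fix $s_0\in\Delta$. For words $u,\tilde u$, put
\[
\alpha=a_{\tilde u}/a_u,\qquad\beta=(b_{\tilde u}-b_u)/a_u .
\]

\emph{Step 1: there is a sequence of pairs with $\alpha(s_0)\to1$, $\beta(s_0)\to0$ and $\beta(s_0)\neq0$.} We work at $s_0$. Consider the words of $n$ letters taken from $F_1,\dots,F_R$. They are distinct inverse branches of one iterate, so their base points are distinct. By (\ref{elower}) and Lemma \ref{lsystem}(3), $\sum|a_u|^2\geq\vartheta^n$ for some $\vartheta>1$.

Fix $\delta>0$. The numbers $\log a_u$, taken modulo $2\pi i$, lie in $O(n)$ cells of diameter $\delta$. So there is a cell, containing $\log a$ say, which corresponds to at least $c\,\vartheta^n/(n|a|^2)$ words. Here $c>0$ depends only on $\delta$. The numbers $b_u$ lie in a bounded subset of $\C$. Hence, for large $n$, two of these words satisfy $|b_{\tilde u}-b_u|<\delta|a|$. For this pair, $\alpha-1$ and $\beta$ are $O(\delta)$.

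If $b_{\tilde u}=b_u$, replace the pair by $(\tau\sigma^mu,\tau\sigma^m\tilde u)$. As $m\to\infty$, we have
\[
a_{\tau\sigma^mu}=\lambda^{-m}(a_\tau a_u+o(1)),\qquad b_{\tau\sigma^m\tilde u}-b_{\tau\sigma^mu}=o(\lambda^{-m}),
\]
and similarly for $a_{\tau\sigma^m\tilde u}$. So the new $\alpha$ tends to the old one, and the new $\beta$ tends to zero. Since $u(0)\neq\tilde u(0)$, Lemma \ref{lexp}(3) shows that the new $\beta$ is non-zero for infinitely many $m$.

\emph{Step 2: there is a function $T$ without zeros such that $K\cup(K+\lambda^{-i}T)$ is non-crossing for every $i\geq0$.} Along the sequence of Step 1, choose $m\to\infty$ so that $|\lambda^m\beta|$ lies in $[1,|\lambda|]$ at $s_0$. Put $T_m=\lambda^m\beta$. Apply to $K$ the operation $\kappa\mapsto\lambda^{m-i}(\kappa-b_u)/a_u$. By (\ref{ezoom}), the words $u$, $\tilde u$, $u\sigma^{m-i}v$ and $\tilde u\sigma^{m-i}v$ give the non-crossing functions
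\[
0,\qquad\lambda^{-i}T_m,\qquad b_v+o(1),\qquad\lambda^{-i}T_m+\alpha\bigl(b_v+o(1)\bigr).
\]
Take $i=0$ and $v=\tau$, and recall that $b_\tau$ has no zero. The ratios (\ref{eratio}) show that $T_m$ and $\alpha$ are locally bounded. Pass to limits $T$ and $\alpha_\infty$. Then $K\cup(\alpha_\infty K+\lambda^{-i}T)$ is non-crossing for every $i$.

Since $0\in K$ and $T(s_0)\neq0$, the function $T$ has no zero. Letting $i\to\infty$, we see that $b_\tau$ and $\alpha_\infty b_\tau$ are non-crossing. They agree at $s_0$, so $\alpha_\infty\equiv1$.

\emph{Step 3: the exponents are proportional.} By (\ref{ezoom}), we can fix $m$ such that $|b_{v\sigma^m\tau}-b_v|$ is comparable to $|a_v|$, uniformly in the word $v$. Let $u$ be any non-empty word. Choose $i=i(n)$ so that $|\lambda|^{-i}$ and $|a_{u^n}|$ are comparable at $s_0$. Apply (\ref{eratio}) to
\[
\kappa_0=b_{u^n},\qquad\kappa_1=b_{u^n\sigma^m\tau},\qquad\kappa_2=b_{u^n}+\lambda^{-i}T .
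\]
It follows that $|\lambda|^{-i}$ and $|a_{u^n}|$ are comparable locally uniformly on $\Delta$. By (\ref{erate}), $\log|\lambda_u|/\log|\lambda|=\lim i(n)/n$ at every point of $\Delta$. So this ratio is constant for every $u$, contrary to the hypothesis.
\end{proof}

\section{Bifurcation of a degenerate tangency}\label{unfold}

\subsection{Strategy for the proof of Proposition \ref{punfold}}
We first reduce the unfolding to a pair of quadratic polynomials
\[
Q_i(\zeta)=(\zeta^2-c_i)/A_i\qquad(i=0,1),
\]
in which both constants $c_i$ are free. We then find a blender for this pair.

\begin{proposition}\label{preduce}
Let $g_0$ have a degenerate tangency. There are $A_0,A_1\neq0$ with the following property. Let $\mathbb E\subset\C^2$ be a bidisc. For large $n$, there are a finite branched cover $\mathcal P_n$ of $\mathbb E$ and a holomorphic map $\mathcal P_n\to\HH$, which tends uniformly to $g_0$ as $n\to\infty$. There are also local coordinates $(\zeta,\omega)\in\C\times\C^{k-1}$ on $\PP^k$ and maps $(\hat Z_i,\hat W_i)$, holomorphic in $g\in\HH$ near $g_0$, such that the following holds.
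\begin{enumerate}
\item If $\zeta^2=\hat Z_i(\tilde\zeta,\tilde\omega)$ and $\omega=\hat W_i(\tilde\zeta,\tilde\omega)$, then a fixed iterate $g^{N_i}$ sends $(\zeta,\omega)$ to $(\tilde\zeta,\tilde\omega)$. The set $\{\zeta=0\}$ is critical for this iterate.
\item $(\hat Z_i,\hat W_i)-(c_i+A_i\tilde\zeta,0)\to0$ on compact sets, uniformly on $\mathcal P_n$. Here $(c_0,c_1)$ is the projection to $\mathbb E$.
\item On $\mathcal P_n$, the set $J(g)$ meets $\{|\zeta|\leq C,\ |\omega|\leq1\}$, where $C$ does not depend on $n$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{pmodel}
Suppose that $|A_1|\leq|A_0|$. There are $(c_0^*,c_1^*)$, a repelling fixed point $\alpha$ of $Q_0$, and discs $D'\Subset D\Subset\tilde D$ centred at $\alpha$, such that the following holds.
\begin{enumerate}
\item There are univalent inverse branches $\Gamma_0,\dots,\Gamma_r$ of compositions of $Q_0$ and $Q_1$, which map the closure of $\tilde D$ into $\tilde D$, and $\overline D\subset\bigcup_j\Gamma_j(D')$. The map $\Gamma_0$ is the branch of $Q_0^{-1}$ which fixes $\alpha$.
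\item For some $N$, the function $c_0\mapsto\alpha(c_0)-Q_0^N(0)$ has an isolated zero at $c_0^*$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{punfold}]
After exchanging $\psi_0$ and $\psi_1$ if necessary, we have $|A_1|\leq|A_0|$. Let $\mathbb E$ be a bidisc around $(c_0^*,c_1^*)$ so small that the inclusions in Proposition \ref{pmodel}(1) persist. Put $\mathbb B=\tilde D\times\{|\omega|<1\}$. Below, $n$ is large and $o(1)$ refers to $n\to\infty$.

\emph{Step 1: the blender.} On $\mathcal P_n$, Proposition \ref{preduce} gives inverse branches $\Phi_j=(\Phi_j',\Phi_j'')$ of iterates of $g$, with $\Phi_j=(\Gamma_j,0)+o(1)$ on $\mathbb B$. They map $\mathbb B$ into a compact subset, so they contract its Kobayashi metric. Each sequence $\mathbf j=(j_1,j_2,\dots)$ defines a point $x_{\mathbf j}(g)=\lim\Phi_{j_1}\cdots\Phi_{j_m}(\mathbb B)$. It is holomorphic in $g$ and continuous in $\mathbf j$. Write $x_0(g)$ for the fixed point of $\Phi_0$.

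By a \emph{graph} we mean a set $\{\zeta=\eta(\omega)\}$, where $\eta$ is a holomorphic function from the unit ball to $D$. Given a graph, choose $j$ with $\eta(0)\in\Gamma_j(D')$. By the Schwarz lemma, the equation $\Phi_j'=\eta\circ\Phi_j''$ is uniformly close to $\Gamma_j(\zeta)=\eta(0)$. By Rouch\'e's theorem it defines a new graph, which $\Phi_j$ sends into the old one. Repeating this, we see that every graph contains a point $x_{\mathbf j}(g)$.

If the graph contains $x_0(g)$, then $\eta(0)=\alpha(c_0)+o(1)$. So we may choose $j=0$, and the new graph again contains $x_0(g)$. All these properties persist for maps of $\HH$ near the image of $\mathcal P_n$.

\emph{Step 2: a postcritical graph.} Start from $\{\zeta=0\}$, and apply the relation of index $0$ in Proposition \ref{preduce}(1) forward $N$ times. At each step, Rouch\'e's theorem solves $\hat Z_0=(\eta\circ\hat W_0)^2$ in the form $\tilde\zeta=Q_0(\eta(0))+o(1)$. We obtain a postcritical hypersurface $\{\zeta=\eta_g(\omega)\}$ with $\eta_g=Q_0^N(0)+o(1)$. It depends holomorphically on $g$. Put $F(g,\zeta,\omega)=\zeta-\eta_g(\omega)$.

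On the part of $\mathcal P_n$ above $\{c_1=c_1^*\}$ we have
\[
F(g,x_0(g))=\alpha(c_0)-Q_0^N(0)+o(1).
\]
Take the product over the fibres of the cover, and apply the argument principle on a small circle around $c_0^*$. We get $g_n$ with $F(g_n,x_0(g_n))=0$, with $c_0\to c_0^*$, and with $g_n\to g_0$. In particular, $\eta_{g_n}$ defines a graph through $x_0(g_n)$.

\emph{Step 3: the blender lies in $J$.} At $c_0=c_0^*$, the point $\alpha$ lies in the Julia set of $Q_0$, and $Q_0$ has no finite exceptional point. So some iterate of $Q_0$ maps $D$ over $\{|\zeta|\leq C\}$. By Proposition \ref{preduce}(2), (3) and the continuity of roots, a point of $J(g_n)$ has a preimage in $\mathbb B$. By (F1), $J(g)$ meets $\mathbb B$ for all $g$ in a connected neighborhood $\mathcal W$ of $g_n$. Hence all the points $x_{\mathbf j}(g)$ lie in $J(g)$. Those with periodic $\mathbf j$ are $J$-points.

\emph{Step 4: an open set of bifurcations.} By (G1), there is $g'\in\mathcal W$ with $F(g',x_0(g'))\neq0$. Fix $m$ such that $F(g',\cdot)$ has no zero on $\Phi_0^m(\mathbb B)$. For $g=g_n$ we may choose $j=0$ in the first $m$ steps of Step 1, starting from the graph of $\eta_g$. By continuity, the same is true on a neighborhood $\Omega\subset\mathcal W$ of $g_n$.

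Let $g\in\Omega$. There is a sequence $\mathbf j$ beginning with $m$ zeros such that $F(g,x_{\mathbf j}(g))=0$. The function $F(\cdot,x_{\mathbf j}(\cdot))$ on $\mathcal W$ vanishes at $g$ but not at $g'$. By Hurwitz's theorem, for periodic sequences tending to $\mathbf j$, the corresponding functions have zeros tending to $g$. At each such zero a $J$-point is postcritical. By (\ref{emis}), $g\in\Bif$.

Thus $g_n\in\mathrm{int}\,\Bif$, and $g_n\to g_0$.
\end{proof}

\subsection{Proof of Proposition \ref{preduce}}
\begin{proof}
We use the coordinates $(z,w)$ of Section \ref{sfold} on a small closed polydisc $P$ where $\psi_0$ and $\psi_1$ are defined. Put
\[
(Z_i,W_i)=(Z_g,x')\circ\Lambda^{-n}\circ\psi_i .
\]
If $z^2=Z_i(\tilde z,\tilde w)$ and $w=W_i(\tilde z,\tilde w)$, then $G(z,w)=\Lambda^{-n}\psi_i(\tilde z,\tilde w)$. So a fixed iterate of $g$ sends $(z,w)$ to $(\tilde z,\tilde w)$.

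Choose a constant $\vartheta$ with $|\lambda_1|<\vartheta<|\lambda_j|$ for $j\geq2$, on a compact neighborhood of $g_0$. Put $\eps=\lambda_1(g)^{-n}$ and $\eps'=\vartheta^{-n}$. Uniformly on this neighborhood and on $P$,
\begin{equation}\label{elimit}
\eps^{-1}\bigl(Z_i-Z_g(0)\bigr)\to\pi\psi_i,\qquad W_i/\eps'\to0,\qquad\eps'/\eps\to0 .
\end{equation}

Let $g$ vary in the surface of (DT2), and introduce an unknown $t\in\C$. For $(c_0,c_1)\in\mathbb E$, consider the three equations
\[
Z_g(0)=\eps t,\qquad t+\eps^{-1}\bigl(Z_i(0,0)-Z_g(0)\bigr)=\eps c_i\quad(i=0,1).
\]
By (\ref{elimit}), they converge to $Z_g(0)=0$ and $t+\pi\psi_i(Y)=0$. By (DT2), this limit system has an isolated solution with $g=g_0$. Hence, for large $n$, the nearby solutions form a finite branched cover $\mathcal P_n$ of $\mathbb E$, and they tend to this solution. On $\mathcal P_n$ we have $Z_i(0,0)=\eps^2c_i$.

Put $z=\eps\zeta$, $w=\eps'\omega$, $\hat Z_i=\eps^{-2}Z_i$ and $\hat W_i=W_i/\eps'$. Then (1) holds. Let $A_i=\partial_z(\pi\psi_i)(Y)$ at $g_0$; this is non-zero by (DT1). By (\ref{elimit}), the first and second derivatives of $Z_i$ are $O(\eps)$, and $\eps^{-1}\partial_zZ_i(0,0)\to A_i$. Taylor's formula gives (2).

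For (3), note that $\Psi(Y)$ is a preimage of $p$ under $g_0$. By (F1), $J(g)$ has a point in $P$ for large $n$. On $\mathcal P_n$ we have
\[
|Z_0(\tilde z,\tilde w)|\leq C_1|\eps|\bigl(|\eps|+|\tilde z|+|\tilde w|\bigr),\qquad|W_0|\leq\eps'\leq|\eps| .
\]
So we can take successive preimages of that point in $P$, by the relation of index $0$. From the second step on, they satisfy $|\omega|\leq1$ and $|\zeta|^2\leq C_1(2+|\tilde\zeta|)$. Eventually $|\zeta|\leq C$, where $C$ depends only on $C_1$. All these points lie in $J(g)$.
\end{proof}

\subsection{Proof of Proposition \ref{pmodel}}
\begin{proof}
We parametrize $Q_0$ by the multiplier $\kappa$ of a fixed point. Thus $\alpha=A_0\kappa/2$ and $c_0=\alpha^2-A_0\alpha$. Put $A=Q_1'(\alpha)=\kappa A_0/A_1$ and $K=2|A_0/A_1|$. If $1<|\kappa|<2$, then $1<|A|<K$.

Fix $\kappa_0$ on the unit circle, not a root of unity. Choose $m_0$ such that the points $\kappa_0^m$, $0\leq m\leq m_0$, are $1/(2K)$-dense in the circle. Then every $\kappa$ close to $\kappa_0$ with $|\kappa|>1$ has the following property:
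\begin{equation}\label{ecover}
\text{if }|\kappa|^{-1}\leq|X|\leq1,\text{ then }|\kappa^mX-1|<1/K\text{ for some }0\leq m\leq m_0 .
\end{equation}

At $\kappa_0$ the quadratic family has a non-persistent neutral fixed point, so the critical orbit is not a normal family there \cite{MSS}. By Montel's theorem, it cannot avoid both $\alpha$ and $-\alpha$ for all nearby parameters. Since $Q_0(-\alpha)=\alpha$, there are $\kappa$ arbitrarily close to $\kappa_0$ and $N$ with $Q_0^N(0)=\alpha$. The cycles of a critically finite polynomial are repelling or superattracting, so $|\kappa|>1$. The relation $Q_0^N(0)=\alpha$ does not hold identically, because $0$ escapes for large $c_0$. This fixes $c_0^*$ and proves (2).

For small $\rho>0$, choose $c_1^*$ so that $Q_1(\alpha)=\alpha-A\rho$. In the coordinate $X=(\zeta-\alpha)/\rho$, as $\rho\to0$,
\[
Q_0\to\kappa X,\qquad Q_1\to A(X-1),
\]
locally uniformly. So $Q_0$ and the maps $Q_1Q_0^m$, $0\leq m\leq m_0$, have inverse branches converging to
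\[
X\mapsto X/\kappa\qquad\text{and}\qquad X\mapsto\kappa^{-m}(1+X/A).
\]
Since $|\kappa|>1$ and $|A|>1$, these affine maps send a large closed disc $\{|X|\leq R_0\}$ into its interior. The first one maps the open unit disc onto $\{|X|<|\kappa|^{-1}\}$. By (\ref{ecover}), the images of the open unit disc under the others cover the rest of the closed unit disc. By compactness, the images of a slightly smaller disc still cover the closed unit disc. These inclusions persist for small $\rho$. This gives (1), with $D=\{|X|<1\}$ and $\tilde D=\{|X|<R_0\}$.
\end{proof}

\end{document}
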